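\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Qb{\bar{\mathbb Q}}
\def\A{{\mathbf A}}
\def\B{{\mathbf B}}
\def\G{{\mathbf G}}
\def\M{{\mathbf M}}
\def\T{{\mathbf T}}
\def\DD{{\mathcal D}}
\def\LL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\O{{\mathcal O}}
\def\g{\mathfrak{g}}
\def\bb{\mathfrak{b}}
\def\uu{\mathfrak{u}}
\def\p{\mathfrak{p}}
\def\fL{\mathfrak{L}}
\def\fT{\mathfrak{T}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Lie{\mathrm{Lie}}
\def\Fil{\mathrm{Fil}}
\def\ord{\mathrm{ord}}
\def\der{\mathrm{der}}
\def\dR{\mathrm{dR}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}
\def\diag{\mathrm{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
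\newtheorem{rem}[thm]{Remark}

\title[Absolute Tate classes]{Absolute Tate classes on abelian varieties with few endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A conjecture of Ogus, the crystalline counterpart of the Mumford--Tate
conjecture, predicts that a de Rham class on an abelian variety over a number
field is a Hodge class if almost all crystalline Frobenii fix it. We prove it
for all powers of a $g$-dimensional abelian variety whose endomorphism algebra
$E$ is $\Q$ or an imaginary quadratic field, provided that $2g/[E:\Q]$ is not a
perfect power. The Mumford--Tate conjecture is not assumed. The result covers
the infinitely many dimensions in which the $\ell$-adic Lie algebra might act
through an exterior power.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\Qb$ be a number field and $X$ an abelian variety of dimension
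$g>0$ over $K$. Throughout, we assume that the algebra
$E=\End(X_{\Qb})\otimes\Q$ is either $\Q$ or an imaginary quadratic field, and
we put
$$r=\frac{2g}{[E:\Q]}.$$
For a prime $\ell$, let $T_\ell(X)$ be the Tate module,
$V_\ell(X)=T_\ell(X)\otimes\Q$, and $G_\ell$ the Zariski closure of the image
of $\Gal(\Qb/K)$ in $\GL(V_\ell(X))$. Bogomolov \cite{Bog} showed that this
image is open in $G_\ell(\Q_\ell)$ and that $G_\ell$ contains the homotheties.
Zarhin \cite{ZarH} showed that in characteristic $p$ the Lie algebra of the
image may miss the homotheties, even for a non-constant simple $X$ with $E$
imaginary quadratic. Over number fields one expects Frobenius elements to
generate everything that Hodge theory permits: the Mumford--Tate conjecture says
that the identity component of $G_\ell$ is the Mumford--Tate group of $X$. The
following result is \cite[Th.~5.14]{Pink}.

\begin{thm}[Pink]\label{pink}
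Suppose that $E=\Q$ and that $2g$ is neither a $k$th power nor
$\binom{2k}{k}$ for any odd $k>1$. Then $G_\ell=\GSp_{2g}$ for all $\ell$.
\end{thm}

The binomial coefficients are excluded because $G_\ell$ might act through an
exterior power of a special linear group. The same obstacle appears when $E$ is
imaginary quadratic and $g=\binom{n}{k}$ with $2\le k\le n-2$.

There is a parallel question for de Rham cohomology. For almost all finite
places $v$ of $K$, the space $H^{j}_{\dR}(X^m/K)\otimes K_v$ carries the
semilinear crystalline Frobenius $\varphi_v$. A class
$t\in H^{2i}_{\dR}(X^m/K)$ is called an {\sl absolute Tate class} if
$\varphi_vt=p^it$ for almost all $v$, where $p$ is the residual characteristic
of $v$. It is called a {\sl Hodge class} if $(2\pi\sqrt{-1})^{-i}t$ is rational
and of type $(i,i)$ for one, and hence every \cite{Del}, complex embedding of
$K$. Hodge classes are absolute Tate classes \cite{Ogus,Bl}. We say that
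{\sl Ogus's conjecture holds for $X$} if the converse is true for all $m$ and
$i$ and over all finite extensions of $K$ \cite[2.4, 4.11.3]{Ogus}.

Ogus proved his conjecture for abelian varieties of CM-type and for elliptic
curves. For endomorphisms it follows from Bost's algebraicity theorem
\cite{Bost}. Tang \cite{Tang} deduced it from the Mumford--Tate conjecture when
$K=\Q$ and $G_\ell$ is connected. She also proved it for certain families over
other fields, among them simple abelian varieties of prime dimension with
nontrivial endomorphisms. Her proofs use known cases of the Mumford--Tate
conjecture. Here we prove Ogus's conjecture over an arbitrary number field,
without identifying $G_\ell$.

\begin{thm}\label{mainQ}
Suppose that $E=\Q$. If $2g$ is not a $k$th power for any odd $k>1$, or if
$g=4$, then Ogus's conjecture holds for $X$.
\end{thm}

\begin{thm}\label{mainE}
Suppose that $E$ is an imaginary quadratic field. If $g$ is not of the form
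$a^k$ with integers $a,k\ge2$, then Ogus's conjecture holds for $X$.
\end{thm}

\begin{rem}
\begin{itemize}
\item[(i)] The main point is that binomial coefficients are allowed. Theorem
\ref{mainQ} covers $g=10,126,1716,\dots$, as well as every $g<16$. Theorem
\ref{mainE} covers $g=10,15,20,21,28,\dots$, with no condition on the action of
$E$ on $\Lie(X)$.
\item[(ii)] We do not prove the Mumford--Tate conjecture in these dimensions,
nor Ogus's conjecture in the excluded ones. See Remark \ref{limit}.
\end{itemize}
\end{rem}

The proof has two parts. The first concerns a single prime. Let $X^\natural$ be
the universal vector extension of $X$. Its Lie algebra $H$ is the dual of
$H^1_{\dR}(X/K)$, and the Hodge filtration is given by $F=\ker(H\to\Lie(X))$.
Assume that all endomorphisms of $X$ are defined over $K$, and fix an embedding
$E\subset\Qb$. Let $U\subset H\otimes\Qb$ be the $r$-dimensional subspace on
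which $E$ acts through this embedding. Then $H\otimes\Qb=U\oplus U'$, where
$U'=0$ if $E=\Q$ and $U'$ is the conjugate eigenspace otherwise. If $K_v=\Q_p$
and $X$ has good reduction $X(v)$ at $v$, then the Frobenius endomorphism
$\pi_v$ of $X(v)$ acts on $H\otimes K_v$.

\begin{thm}\label{slope}
Let $p$ be an odd prime and $\Qb\subset\Qb_p$ an embedding that induces a place
$v$ of good reduction with $K_v=\Q_p$. Let $\Lambda\subset U$ be a
$\Qb$-subspace and $W\subset U\otimes\Qb_p$ a sum of eigenspaces of $\pi_v$.
Then
$$\dim\big((\Lambda\otimes\Qb_p)\cap W\big)\le\frac{\dim\Lambda\cdot\dim W}{r}.$$
\end{thm}

In the exterior power case, Theorem \ref{slope} implies that an absolute Tate
class is $p$-adically Galois-invariant for a positive proportion of the primes
$p$. The second part shows that the formal deformation space of $X$ together
with its absolute Tate classes is algebraic. We use a Schneider--Lang argument,
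in the tradition of \cite{Chud,Bost}, at many points isogenous to $X$ at once.
Isogenies of $p$-power degree improve the basic inequality by a constant times
$(\log p)/p$, and the sum of these improvements diverges.

Theorem \ref{slope} is proved in Section \ref{FE}. Section \ref{MG} describes
the groups attached to a hypothetical counterexample, and Section \ref{ST}
studies its deformation space. The proofs of Theorems \ref{mainQ} and
\ref{mainE} are completed in Section \ref{HT}.

\section{Frobenius eigenspaces}\label{FE}

The argument is modelled on Waldschmidt's algebraic subgroup theorem
\cite{Wald}. The crystalline nature of the universal vector extension takes the
place of complex periods. The zero estimate is Philippon's argument \cite{Phil};
compare \cite{Nak}.

\begin{proof}[Proof of Theorem \ref{slope}]
Put $\lambda=\dim\Lambda/r$ and suppose that
$$\delta:=\dim((\Lambda\otimes\Qb_p)\cap W)-\lambda\dim W>0.$$

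{\sl Step 1. A filtration.} The space $W$ is the image of an idempotent
$e\in E[\pi_v]\otimes L$, for some number field $L\subset\Qb$. Put
$A=X\otimes_\Z\O_L\cong X^{[L:\Q]}$ and $a=\dim A$. Let $B$ be the abelian
subvariety of $A(v)$ cut out by $e$, and $b=\dim B$. We have
$$\g:=\Lie(A^\natural)\otimes\Qb=\bigoplus_{L\hookrightarrow\Qb}H\otimes\Qb.$$
The subspace $\bb=e(\g\otimes\Qb_p)$ has dimension $2b$ and is the direct sum of
its components. Its component in the first summand, the one indexed by the
inclusion of $L$, is $W$.

Choose a basis of $\g$ compatible with this direct sum and, in the first
summand, with $\Lambda$, $U$ and $U'$. In the first summand, give weight
$1-\lambda$ to the basis vectors in $\Lambda$ and weight $-\lambda$ to the other
basis vectors in $U$. Give weight $0$ to all remaining basis vectors. The spans
of the vectors of weight $\ge\theta$ form a filtration of $\g$. Call a basis
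{\sl adapted} if each step of the filtration is spanned by a part of it. The
{\sl degree} of a subspace is the sum of the weights of the induced filtration.
Thus $\deg\g=0$ and $\deg\bb=\delta$.

For every abelian subvariety $A'$ of $A_{\Qb}$ we have
\begin{equation}\label{ss}
\deg\Lie(A'^\natural)\le0.
\end{equation}
Indeed, since $E$ is the whole endomorphism algebra, this space is
$(U\otimes N)\oplus(U'\otimes N')$ for subspaces $N,N'$ of $\Qb^{[L:\Q]}$. The
second part has degree $0$. The projection of $U\otimes N$ to the first summand
respects the filtrations, its image is $0$ or $U$, and its kernel has pure
weight $0$.

{\sl Step 2. Sections.} We view $A$ as an abelian scheme over the local ring of
$K$ at $v$ and fix a very ample line bundle $\LL$ on it. Functions on
$A^\natural$ are filtered by their degree on the fibres of $A^\natural\to A$,
and translations preserve this filtration. The group $H^1(A,\O)$ dies in the
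cohomology of the sheaf of functions of fibre degree $\le1$. Hence the pullback
of $\LL$ to $A^\natural$ has a connection $\nabla$ whose coefficients have fibre
degree $\le1$. Their linear part is the Atiyah class of $\LL$, which is
nondegenerate over $K$. Global functions on $A^\natural_K$ are constant, so the
commutators $[\nabla_\xi,\nabla_{\xi'}]$, for $\xi,\xi'\in\g$, are scalars.

Let $D$ be a large integer. The letter $c$ denotes positive constants
independent of $D$. Put $\varepsilon=1/10$, fix
$0<\eta<\min(\varepsilon,\varepsilon\delta/(2a+1))$, and put
$$k=D^2,\qquad T=(Dk)^{1/2}k^\eta,\qquad T_\theta=Tk^{\varepsilon\theta},\qquad
N_0=\lceil k^{1+\eta}\rceil.$$
Note that $1\le T_\theta\le k$ for all weights $\theta$. If $\xi$ has weight
$\theta$, assign the cost $1/T_\theta$ to the operator $\nabla_\xi$ on $\LL^D$.
Let $\DD_s$ be the span of the products of total cost $\le s$. It is spanned by
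the ordered monomials of cost $\le s$ in any adapted basis. Operators in $\DD_1$
have order $\le k$.

Choose $v$-integral sections $s_0,\dots,s_a$ of $\LL$ with algebraically
independent ratios $s_i/s_0$. Choose $v$-integral
$\xi_1,\dots,\xi_a\in\Lie(A^\natural)$ that lift a basis of $\Lie(A)$. Consider
the sections
\begin{equation}\label{secs}
\nabla_{\xi_1}^{\beta_1}\cdots\nabla_{\xi_a}^{\beta_a}
(s_0^{\alpha_0}\cdots s_a^{\alpha_a}),\qquad|\alpha|=D,\quad|\beta|\le k.
\end{equation}
Their terms of top fibre degree show that they are linearly independent. There
are at least $c(Dk)^a$ of them. Apply to them monomials of order $\le k$ in our
basis of $\g$, and evaluate at $0$. By the Leibniz rule in a fixed affine chart,
the values lie in a fixed number field, have a common denominator $\le e^{ck}$,
and have all conjugates $\le k^{ck}$ in absolute value.

Lift $B$ to a formal abelian scheme $\mathcal B$ over $\Z_p$. The universal
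extension is a crystal \cite[Ch.~II]{MM} and $p$ is odd. So the inclusion of $B$
lifts to a homomorphism $\iota$ from $\mathcal B^\natural$ to the $p$-adic
completion of $A^\natural$, and the image of $d\iota$ spans $\bb$.

\begin{lem}\label{entropy}
Let $\O$ be the ring of integers of a fixed finite extension of $\Q_p$. The
pullbacks $\iota^*f$ of the $\O$-integral sections $f$ of $\LL^D$ of fibre
degree $\le2k$ fall into at most $\exp(cD^bN_0^{b+1})$ classes modulo $p^{N_0}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{entropy}]
Locally on $\mathcal B$, write the points of $\mathcal B^\natural$ as $(u,w)$
with $w$ in the vector group. We have $d\iota(w)=\xi(w)+p\xi'(w)$, where $\xi$
and $\xi'$ are integral linear maps and $\xi(w)$ lies in the vector group of
$A^\natural$. Therefore, in a local trivialization of $\LL$,
$$f(\iota(u,w))=\sum_{j\ge0}\frac{p^j}{j!}\,(\xi'(w)^jf)\big(\iota(u,0)+\xi(w)\big).$$
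Since $\ord_p(p^j/j!)\ge j/2$, this has degree $\le2k+2N_0\le4N_0$ in $w$ modulo
$p^{N_0}$. Filter the pullbacks modulo $p^{N_0}$ by divisibility by a
uniformizer of $\O$. There are at most $cN_0$ steps. Each graded piece embeds in
the space of sections of $\LL^D$ of fibre degree $\le4N_0$ on $B^\natural$, over
the residue field of $\O$. That space has dimension at most $cD^bN_0^b$.
\end{proof}

{\sl Step 3. The auxiliary section.} Over a suitable $\O$, choose an adapted
basis of integral vectors, of which $2b$ lie in the image of $d\iota$ and span
$\bb$. The weights of the other $2a-2b$ vectors add up to $-\delta$. So there
are at most $cT^{2a-2b}k^{-\varepsilon\delta}$ ordered monomials $\partial$ of
cost $\le1$ in these other vectors. By Lemma \ref{entropy}, the logarithm of the
number of possible tuples $(\iota^*\partial f\bmod p^{N_0})_\partial$, for $f$
integral of fibre degree $\le k$, is at most
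$$c\,k(Dk)^a\,k^{(2a+1)\eta-\varepsilon\delta}=o\big(k(Dk)^a\big).$$
By the box principle, some nonzero combination $f$ of the sections \eqref{secs},
with integer coefficients of absolute value $\le e^k$, satisfies
$\iota^*\partial f\equiv0\bmod p^{N_0}$ for all these $\partial$.
Differentiation along $\mathcal B^\natural$ preserves the congruences.

Now return to the algebraic basis of $\g$. For every monomial $\partial$ of cost
$\le1$ in that basis, we get $\ord_p\partial f(0)\ge N_0-ck$. The height of
$\partial f(0)$ is at most $ck\log k=o(N_0)$. By the product formula,
$$\partial f(0)=0\quad\text{for all }\partial\in\DD_1.$$

{\sl Step 4. The zero estimate.} We work over $\Qb$. For $0\le j\le2a$, let
$Z_j\subset A^\natural$ be the set of common zeros of $\DD_{j/2a}f$. Then
$0\in Z_{2a}\subset\dots\subset Z_0\ne A^\natural$. So for some $j$ the sets
$Z_j$ and $Z_{j+1}$ have the same dimension and a common component $Z$ of that
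dimension. Let $G'\ne A^\natural$ be the identity component of the stabilizer of
$Z$. Let $\mathcal J$ be the ideal generated by the translates
$t_z^*(\partial f)$ with $z\in Z$ and $\partial\in\DD_{j/2a}$. Its zero set
$\{\gamma\mid\gamma+Z\subset Z_j\}$ is a finite union of cosets of $G'$, one of
which is $G'$.

Let $A'$ be the image of $G'$ in $A$ and $a'=\dim A'$. By the universal
property, $G'$ contains $A'^\natural$. So $a'<a$ and $\dim G'=2a'+a''$ with
$a''\ge0$. By \eqref{ss}, $\deg\Lie(G')\le a''$.

Since $Z\subset Z_{j+1}$, all derivatives of cost $\le1/2a$ of elements of
$\mathcal J$ vanish on $G'$. Hence all derivatives of cost $\le m/2a$ of
elements of $\mathcal J^m$ vanish on $G'$. Take an adapted basis that contains a
basis of $\Lie(G')$. The colength of $\mathcal J^m$ at the generic point of $G'$
is at least the number of ordered monomials of cost $\le m/2a$ in the
transversal basis vectors. So the Samuel multiplicity of $\mathcal J$ along $G'$
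satisfies
$$e(\mathcal J,G')\ge c\,T^{2(a-a')-a''}k^{-\varepsilon a''}.$$

Compactify $A^\natural$ to a projective bundle over $A$ with boundary divisor
$\Delta$. The underlying vector bundle is an extension of trivial bundles, so
$\Delta$ is nef and $\Delta^{a+1}$ is numerically trivial. The bundles
$\LL^{D+3}\otimes t_z^*\LL^{-D}$ are globally generated. Hence $\mathcal J$ is
generated by sections of the single ample bundle
$\mathcal M=\LL^{D+3}(2k\Delta)$. The refined B\'ezout theorem
\cite[Ch.~12]{Ful} gives
$$e(\mathcal J,G')\,D^{a'}k^{a'+a''}\le
e(\mathcal J,G')\deg_{\mathcal M}\overline{G'}\le(\mathcal M^{2a})\le c(Dk)^a.$$
Since $T\le k^{1-\varepsilon}$, we obtain $k^{2\eta(a-a')}\le c$. This is false
for large $D$.
\end{proof}

\section{Monodromy groups}\label{MG}

From now on $X$ satisfies the hypotheses of Theorem \ref{mainQ} or Theorem
\ref{mainE}. We are free to enlarge $K$ and to replace $X$ by an isogenous
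variety. So we give $X$ a principal polarization and a level $12$ structure.

The group $\GSp(H)$ acts on the spaces $(H^\vee)^{\otimes2i}(i)$, where $(i)$
denotes the twist by the $i$th power of the similitude character. The space
$H^{2i}_{\dR}(X^m/K)(i)$ embeds in a direct sum of copies of
$(H^\vee)^{\otimes2i}(i)$, compatibly with all structures. Let $\M$ and $\A$ be
the subgroups of $\GSp(H)$ that fix all Hodge classes and all absolute Tate
classes respectively, over all finite extensions of $K$. The group $\M$ is a
form of the Mumford--Tate group. Each of $\M$, $\A$ is defined by finitely many
classes, and we assume these to be rational over $K$. By results of Serre
\cite{SerR,SerI}, we may also assume that all $G_\ell$ are connected and that
the fields $K(X[\ell^\infty])$ are linearly disjoint over $K$.

It suffices to prove that $\A\supset\M$. Indeed, an absolute Tate class is then
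a $\Qb$-linear combination of linearly independent Hodge classes. These are
absolute Tate classes too, so the coefficients are fixed by almost all Frobenius
automorphisms. By Chebotarev's theorem they are rational.

For a place $v$ above $p$, let $\G_v\subset\GSp(H\otimes K_v)$ be the form of
$G_p$ given by the $p$-adic comparison theorem. In this section we regard it as
a group over $\Qb_p$. We use the following known facts.

\begin{itemize}
\item[(A)] We have $\A\subset\M$ and $\G_v\subset\M$ \cite{Del,Ogus,Bl}.
Absolute Tate classes lie in $\Fil^0$ \cite[Prop.~4.15]{Ogus}.
\item[(B)] The group $G_\ell$ is reductive with centralizer $E\otimes\Q_\ell$
\cite{Fal}. Its connected center is that of the Mumford--Tate group
\cite{Vas,UY}. Its simple factors are classical and act through minuscule
representations \cite[Cor.~5.11]{Pink}.
\item[(C)] The rank of $G_\ell$ does not depend on $\ell$. For a density one set
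of places $v$, the eigenvalues of $\pi_v$ generate a free abelian group
$\Gamma_v$ of this rank \cite{SerR,LP}.
\item[(D)] There is a cocharacter $\mu$ of $\G_v$ with weights $0$ and $1$ whose
weight $0$ space is $F$. At a place of good reduction, the Newton cocharacter
lies, up to conjugacy, in the convex hull of the Weyl conjugates of $\mu$
\cite[\S2]{Pink}.
\item[(E)] Suppose that a connected reductive group acts faithfully and
irreducibly, and that one of its cocharacters has exactly the weights $0$ and
$1$. Then this cocharacter projects nontrivially to exactly one simple factor,
which we call {\sl active}. The active factor acts through the standard
representation of a classical group, a spin or half-spin representation, or
$\bigwedge^k$ of $\SL_n$ with $n\ge5$ and $2\le k\le n-2$. In the last case the
projection to $\PGL_n$ is conjugate to $\diag(z,1,\dots,1)^{\pm1}$
\cite[\S4]{Pink}.
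\item[(F)] If connected reductive groups $\B_1\subset\B_2\subset\GL(H)$ have the
same rank and the same centralizer in $\End(H)$, then they are equal
\cite{ZarK3}.
\item[(G)] For large $p$, the Zariski closure $\mathcal G_p$ of $G_p$ in
$\GL(T_p(X))$ is reductive over $\Z_p$. The Galois image contains the image of
the $\Z_p$-points of the simply connected cover of $\mathcal G_p^{\der}$
\cite{Win}.
\end{itemize}

Call $v$ {\sl good} if $K_v=\Q_p$ with $p$ odd, $X$ has good reduction at $v$,
$\pi_v\in\A(K_v)$, and $\Gamma_v$ is as in (C). Good places have density one.
For good $v$, the Zariski closure $\T_v$ of the group generated by $\pi_v$ is a
maximal torus of $\G_v$ with character group $\Gamma_v$. It lies in the identity
component $\A^0$. By (B), the eigenvalues of $\pi_v$ on $U$ are distinct.

Call a subgroup of $\M$ {\sl full} if its derived group is $\Sp(U)$ when $E=\Q$,
and $\SL(U)$ otherwise.

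\begin{lem}\label{types}
One of the following holds for all $\ell$ simultaneously.
\begin{itemize}
\item[(a)] $G_\ell$ is full.
\item[(b)] $r$ is not a perfect power, and $G_\ell^{\der}$ acts geometrically on
each irreducible constituent as an exterior power $\bigwedge^k$ of $\SL_n$, with
a fixed $n\ge5$ and $2\le k\le n-2$. If $E\ne\Q$, this representation is not
self-dual.
\item[(c)] $E=\Q$, $g=4$, and $G_\ell^{\der}$ acts geometrically as the tensor
product of the standard representations of three copies of $\SL_2$. In this case
we put $n=2$.
\end{itemize}
In cases {\rm(b)} and {\rm(c)}, the places of ordinary reduction have density
one.
\end{lem}

\begin{proof}
The arguments go back to Serre, Katz and Ogus; compare \cite{NootO,Pink}.

If $E=\Q$ and $g=4$, then (B) leaves only the types $C_4$ and $A_1^3$, which are
distinguished by the rank. By Bertrand's postulate, $\binom{2k}{k}$ is not a
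perfect power. So, by Theorem \ref{pink}, we may assume for the first assertion
that $r$ is not a perfect power. We may also assume that $r>1$.

Let $v$ be good and $\Omega\subset\Gamma_v$ the set of eigenvalues of $\pi_v$ on
$U$. Its convex hull $\Pi$ in $\Gamma_v\otimes\mathbb R$ is, for every $\ell$,
the weight polytope of an irreducible constituent of $G_\ell$. Let
$\Phi\subset\Gamma_v$ be the set of ratios of adjacent vertices of $\Pi$. By
(B), $\Pi$ is the product of the polytopes of the simple factors, and $\Phi$ is
a root system. Each simple factor contributes one irreducible component to
$\Phi$, except that a spin representation of type $B_m$ has a cube as its
polytope and contributes $A_1^m$. So $\Pi$ is canonically a product of polytopes
indexed by the components of $\Phi$.

An element of $\Gal(\Qb/\Q)$ sends $\Omega$ to $\Omega$ or to $p\,\Omega^{-1}$.
Hence it permutes the components of $\Phi$ and preserves the numbers of vertices
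of their polytopes. By (D), $\ord_p$ vanishes on the components that do not come
from the active factor of $\G_v$. Suppose that a component has no conjugate
coming from the active factor. Then it consists of algebraic units all of whose
conjugates have absolute value $1$. These are roots of unity, which is
impossible because $\Gamma_v$ is torsion-free. So all the polytopes have the
same number of vertices.

Since $r$ is not a perfect power, $\Phi$ is irreducible, $G_\ell^{\der}$ is
simple, and the representation is standard or an exterior power. Its type is
determined by $r$ and the rank. If $E=\Q$, it is symplectic. If $E\ne\Q$, it is
not self-dual. Otherwise both weights of $\mu$ on $U$ would have multiplicity
$r/2$, so the connected center of the Mumford--Tate group would consist of
homotheties, and $U\cong U'$ would contradict (B). This proves the first
assertion.

In cases (b) and (c), $\Phi$ is the root system of every $G_\ell$. The number
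$a_v=\sum_{\alpha\in\Phi}\alpha\in\Qb$ is rational, is integral away from $p$,
and satisfies $|a_v|\le\#\Phi$. By (D) and (E), the Newton cocharacter is a
point of a simplex with $n$ vertices. The numbers $\ord_p\alpha$ are differences
of its barycentric coordinates. If $X(v)$ is not ordinary, this point is not a
vertex. Then $\ord_p\alpha>-1$ for all $\alpha$, so $a_v\in\Z$. Now fix $\ell$.
Up to an additive constant, $a_v$ is the trace of Frobenius on $\Lie(G_\ell)$,
and this trace is a nonconstant function on the connected group $G_\ell$. By
Chebotarev's theorem, it takes each value on a set of places of density zero.
\end{proof}

{\sl For the rest of the paper we assume that $\A^0\ne\M$, and we seek a
contradiction.}

\begin{lem}\label{irred}
The group $\A^0$ is reductive, acts irreducibly on $U$, and has the same
connected center as $\M$. Its rank is smaller than that of $\M$. Case {\rm(a)}
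does not occur.
\end{lem}

\begin{proof}
Let $\Lambda\subset U$ be $\A^0$-stable and $v$ good. Then
$W=\Lambda\otimes\Qb_p$ is a sum of eigenspaces of $\pi_v$. Theorem \ref{slope}
gives $\Lambda=0$ or $\Lambda=U$. By duality $U'$ is irreducible or zero, so
$\A^0$ is reductive. The modules $U$ and $U'$ are not isomorphic under $\G_v$,
hence not under $\T_v$. So $\A^0$ and $\M$ have the same centralizer. The
connected center of $\M$ lies in $\T_v\subset\A^0$, so they have the same
connected center. By (F), their ranks differ. In case (a) we would have
$\G_v=\M$ by (B), and $\T_v$ would be a maximal torus of both groups.
\end{proof}

\begin{lem}\label{match}
For every good $v$, the group $\A^0$ contains $\mu$ and the active factor of
$\G_v$.
\end{lem}

\begin{proof}
Write $U\otimes\Qb_p=(\bigwedge^kN)\otimes N'$. Here $N$ is the $n$-dimensional
standard representation of the active factor, which acts trivially on $N'$. In
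case (c) we have $k=1$. After replacing $(N,k)$ by $(N^\vee,n-k)$ if necessary,
the algebraic subspace $\Lambda=(F\otimes\Qb)\cap U$ becomes
$(\omega\wedge\bigwedge^{k-1}N)\otimes N'$ for some $\omega\in N$. Thus
$\dim\Lambda/r=k/n$, and the orbit $\G_v\cdot F$ is the space of lines in $N$.

Let $e_1,\dots,e_n$ be a basis of $N$ that diagonalizes the image of $\T_v$ in
$\PGL(N)$. Suppose that $\omega$ lies in a coordinate hyperplane $N_1$, and put
$W=(\bigwedge^kN_1)\otimes N'$. Then
$$\frac{\dim((\Lambda\otimes\Qb_p)\cap W)}{\dim W}=\frac{k}{n-1}>\frac kn,$$
contrary to Theorem \ref{slope}. So all coordinates of $\omega$ are nonzero, and
$\T_v\cdot F$ is dense in $\G_v\cdot F$.

Let $t$ be an absolute Tate class. It is fixed by $\T_v$ and lies in $\Fil^0$.
By density, it lies in $\Fil^0$ for every filtration in $\G_v\cdot F$. So the
span of $\G_v\cdot t$ is contained in $\Fil^0$, and the nonzero weights of $\mu$
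on this span all have the same sign. The connected center of $\G_v$ lies in
$\T_v$ and acts trivially on the span. Hence $\G_v$ acts on it with determinant
$1$, and all these weights vanish. So all conjugates of $\mu$ fix $t$. The group
they generate contains the active factor.
\end{proof}

\begin{lem}\label{dims}
The group $\M$ is full, and $\dim\A^0\cdot F=n-1<\dim\M\cdot F$.
\end{lem}

\begin{proof}
Let $\B$ be $\A^0$ or $\M$. We claim that $\B$ is either full or of the same
type as $\G_v$.

In case (c), $\B^{\der}$ is an irreducible subgroup of $\Sp_8$ of rank at least
$3$. So it has type $C_4$ or $A_1^3$.

In case (b), Lemma \ref{match} shows that $\B^{\der}$ contains the irreducible
simple group $\G_v^{\der}$. A tensor product of nontrivial representations of a
simple group is reducible, so $\B^{\der}$ is simple. Apply (E) to the image of
$\B$ in $\GL(U)$. Spin representations are excluded because $r$ is not a power
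of $2$. If the representation is standard, then $\B$ is full, because $U$ is
symplectic for $E=\Q$ and not self-dual otherwise. Suppose that it is an
exterior power of $\SL_{n'}$, and restrict the standard representation of
$\mathfrak{sl}_{n'}$ to $\mathfrak{sl}_n$. On it, the semisimple part of $d\mu$
has just two eigenvalues, both nonzero, and one of them has multiplicity one.
Every irreducible constituent has trace zero, so it contains both eigenvalues.
Hence the restriction is irreducible. By (E) and the multiplicity one, it is the
standard representation or its dual. So $n'=n$, and the claim follows.

By Lemma \ref{irred}, $\M$ is full and $\A^0$ is not. Hence
$\A^0\cdot F\cong\P^{n-1}$. The dimension of $\M\cdot F$ is $g(g+1)/2$ or
$\binom{n-1}{k-1}\binom{n-1}{k}$, which is larger.
\end{proof}

\section{Serre--Tate tori and isogenies}\label{ST}

Let $\cS$ be the moduli scheme over $\Z[1/6]$ of principally polarized abelian
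varieties of dimension $g$ with level $12$ structure. Fix an immersion of $\cS$
in a projective space. Let $x\in\cS(K)$ be the point given by $X$. The
Gauss--Manin connection identifies the formal completion of $\cS_K$ at $x$ with
that of the Lagrangian Grassmannian of $H$ at $F$. Let $\fL$ be the formal
subscheme that corresponds to $\A^0\cdot F$. It is smooth of dimension
$$d=n-1.$$

By Lemma \ref{match}, some cocharacter of $\A^0$ splits the Hodge filtration.
Such cocharacters form a torsor under a unipotent group, so one of them is
defined over $K$. The locus where the horizontal extensions of the classes
defining $\A$ stay in $\Fil^0$ contains $\fL$. The splitting shows that it has
the same tangent space as $\fL$. So it equals $\fL$.

Choose functions $z_1,\dots,z_d$ on $\cS_K$, regular and vanishing at $x$, that
restrict to coordinates on $\fL$. They identify the tangent space of $\fL$ with
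$K^d$.

\begin{lem}\label{integral}
For all finite places $w$ outside a finite set $S$, the inclusion of $\fL$
extends to a morphism $\mathrm{Spf}\,\O_w[[z_1,\dots,z_d]]\to\cS$.
\end{lem}

\begin{proof}
For almost all $w$, our splitting cocharacter and the classes $t$ that define
$\A$ are integral at $w$, and $\varphi_w$ fixes these (twisted) classes. Let
$\mathbf N\subset\GSp(H)$ be the vector group over $\O_w$ opposite to the
stabilizer of $F$. We use Faltings's description of the universal deformation
(\cite[\S7]{FalI}, \cite[1.5]{Kis}). It identifies the completion of $\cS$ at
the reduction of $x$ with the completion of $\mathbf N$ at the identity, the
identity section corresponding to $x$. The universal Dieudonn\'e module and its
filtration are constant. Its Frobenius is $\varphi_w$ followed by the
tautological element of $\mathbf N$, with the coordinates of $\mathbf N$ raised
to the $p$th power.

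Restrict this to the vector subgroup of $\mathbf N$ with Lie algebra
$\Lie(\mathbf N)\cap\Lie(\A)$, using coordinates adapted to it. The subgroup is
smooth of relative dimension $d$. On it, the constant tensors $t$ lie in
$\Fil^0$ and are fixed by Frobenius. So $\nabla t$ is fixed by Frobenius, and
iteration shows that it vanishes to infinite order. Thus the tensors are
horizontal, and the subgroup is a smooth model of $\fL$. For almost all $w$, the
$z_i$ are integral along $x$ and give a basis of the cotangent lattice of this
model. They are then coordinates on it.
\end{proof}

\begin{lem}\label{disc}
Let $w$ be an archimedean place or a place in $S$. There is $\rho_w>0$ such that
$\fL$ extends to an analytic map from the closed polydisc of radius $\rho_w$ to
$\cS$, with the following property. For every $m$, prime to the residual
characteristic if $w$ is finite, the $m$-torsion of the universal family is
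geometrically constant on this polydisc.
\end{lem}

\begin{proof}
The period map is a local analytic isomorphism, so $\fL$ converges on some
polydisc. This settles the archimedean case.

Let $w$ be finite. Use level $3$ or $4$, whichever is prime to $w$, and a smooth
toroidal compactification. Near the reduction of $x$, every prime-to-$w$ level
cover is split by an unramified extension together with roots, of order prime to
$w$, of the local equations $q_i$ of the boundary \cite[Ch.~IV, Th.~6.7]{FC}.
Shrink the polydisc so that it has constant reduction and
$|q_i/q_i(x)-1|<1$ on it. All these roots then exist on the polydisc.
\end{proof}

Let $P$ be the set of primes $p$ that are large enough for (G), lie under no
place of $S$, split completely in $K$, and have only good ordinary places above
them. By Lemma \ref{types}, $P$ has positive density. Hence
\begin{equation}\label{div}
\sum_{p\in P}\frac{\log p}{p}=\infty.
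\end{equation}

Let $p\in P$ and let $\p$ be a place of $\Qb$ above $p$. Put $T=T_p(X)$ and let
$T^0\subset T$ be its multiplicative part at $\p$. Since the reduction is
ordinary, the Newton cocharacter is conjugate to $\mu$. So the stabilizer of
$T^0$ in $\mathcal G_p$ is a parabolic subgroup, and there is a cocharacter
$\mu_\p$ of $\mathcal G_p$ over $\Z_p$, of the type of $\mu$, whose weight $1$
part is $T^0$. The active factor is quasi-split and Galois fixes an end of its
Dynkin diagram, so it is split. We identify its adjoint group with $\PGL_n$ so
that $\mu_\p$ projects to $\diag(z,1,\dots,1)$. In terms of matrix units, the
Lie algebra of the unipotent radical is
$$\uu_\p=\bigoplus_{j=2}^n\Z_pe_{1j}\subset\End(T).$$

We recall some facts from \cite{Katz}, fixing a generator of $\Z_p(1)$. The
polarized deformation space of the reduction of $X$, over the Witt vectors of
$\bar\F_p$, is a formal torus. Its cocharacter group consists of the elements of
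$\mathfrak{sp}(T)$ that kill $T^0$ and take values in $T^0$. Let $q$ be the
point given by $X$. The Hodge filtration at a nearby point $qu$ is
$\exp(\log u)F$, where $\log u$ acts on $H$ through the comparison isomorphism.
The $p$-torsion of the universal family is the Kummer extension given by the
tautological point of the torus.

Let $\fT$ be the subtorus with cocharacter group $\uu_\p$. By Lemma \ref{match},
$\exp(\log u)F$ lies in $\A^0\cdot F$ for $u\in\fT$. Both $\fT$ and $\fL$ have
dimension $d$. Therefore
\begin{equation}\label{torus}
\text{$\fL$ is the germ of $q\fT$ at $q$.}
\end{equation}
(Compare Noot's theorem \cite[Th.~2.8]{NootM}.) In particular, $\uu_\p$ spans
the standard lattice in the $\p$-adic tangent space of $\fL$.

For each $p\in P$, fix a place $v_p$ of $K$ above $p$ and a place $\p$ above
$v_p$. Let $\Sigma_p$ be the set of the weight $0$ subspaces of $X[p]$ for the
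$\mathcal G_p(\F_p)$-conjugates of $\mu_\p$. It depends only on $v_p$. Its
elements are Lagrangian subgroups, and they correspond to the hyperplanes of
$\F_p^n$. By (G), $\Gal(\Qb/K)$ acts transitively on $\Sigma_p$.

For a finite set $I\subset P$, put $\Sigma_I=\prod_{p\in I}\Sigma_p$. For
$y=(y_p)\in\Sigma_I$, the quotient $X_y=X/\sum y_p$ is principally polarized and
inherits a level $12$ structure. Dividing the universal family over $\fL$ by the
same subgroup gives a morphism $j_y:\fL_{\Qb}\to\cS$.

\begin{lem}\label{local}
Let $f$ be a homogeneous polynomial of degree $D$ with integer coefficients.
Suppose that $f\circ j_{y'}$ vanishes to order at least $m$ for every
$y'\in\Sigma_I$. Let $y\in\Sigma_I$, $p\in I$ and $\p\mid p$. Divide $f$ by the
$D$th power of a coordinate that is $\p$-adically largest at $X_y$, and let $Q$
be the part of degree $m$ of the resulting power series $f\circ j_y$.
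\begin{itemize}
\item[(i)] The form $Q$ is integral on the lattice spanned by $\uu_\p$.
\item[(ii)] Suppose that $\p\mid v_p$. There is an injection from the set of
lines in $\uu_\p/p\uu_\p$ to $\Sigma_p$, independent of $f$ and $I$, with the
following property. If $y_p$ corresponds to the line spanned by $u\in\uu_\p$,
then the tangent vectors whose images under $dj_y$ are integral form the lattice
spanned by $\uu_\p$ and $p^{-1}u$. The form $Q$ is integral on this lattice.
\end{itemize}
\end{lem}

\begin{proof}
Put $T'=T_p(X_y)$, so that $pT'\subset T\subset T'$. Put
$\uu'=(\uu_\p\otimes\Q)\cap\End(T')$. Let $q'$ be the Serre--Tate point of $X_y$
and $\fT'$ the subtorus with cocharacter group $\uu'$. An isogeny of families
identifies the Gauss--Manin connections and the Hodge filtrations. So, by
\eqref{torus},
$$j_y(qu)=q'\exp_{\fT'}(\log u)$$
for $u\in\fT$ near $1$. The restriction of $f$ to $q'\fT'$ is an integral power
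series. Hence $Q$ is integral on the lattice spanned by $\uu'$, which is the
lattice of vectors with integral image under $dj_y$.

(i) The inclusion $p\uu_\p\subset\uu'$ gives a homomorphism $\psi:\fT\to\fT'$
with $\log\psi(s)=p\log s$. Put $J(s)=q'\psi(s)$. Then $J(s)=j_y(qs^p)$ near
$s=1$, and $f\circ J$ is an integral power series.

Pull the universal family back by $s\mapsto qs^p$. Its $p$-torsion becomes
geometrically constant on the open polydisc, and $\zeta\in\fT[p]=\uu_\p/p\uu_\p$
acts on it by $1\pm\zeta$. The prime-to-$p$ torsion is constant as well. By
analytic continuation, $J$ classifies the quotient of this family by $\sum y_p$
on the whole polydisc. Since $1\pm\zeta\in\mathcal G_p(\F_p)$ preserves
$\Sigma_p$, the germ of $J$ at $\zeta$ is $s\mapsto j_{y'}(qs^p)$ for some
$y'\in\Sigma_I$. So $f\circ J$ vanishes to order at least $m$ at every point of
$\fT[p]$.

In multiplicative coordinates, write
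$$f\circ J=\sum_{0\le\beta_i<p}c_\beta(u)\,s^\beta,\qquad u=s^p,$$
where the $c_\beta$ are integral power series in $u_1-1,\dots,u_d-1$. The matrix
$(\zeta^\beta)$ is invertible in characteristic $0$. So every $c_\beta$ vanishes
to order at least $m$ at $u=1$. The form $Q$ is the sum of their parts of degree
$m$, and is therefore integral.

(ii) If $y_p$ is the weight $0$ space of a conjugate $\mu'$ of $\mu_\p$ over
$\Z_p$, then $T'=p^{-1}\mu'(p)T$. Take for $\mu'$ the Weyl conjugate that
projects to $\diag(1,z,1,\dots,1)$. It corresponds to the hyperplane
$\langle e_1,e_3,\dots,e_n\rangle$, and
$$\uu'=p^{-1}\Z_pe_{12}\oplus\bigoplus_{j>2}\Z_pe_{1j}.$$
Now conjugate by $\SL_{n-1}(\Z_p)$, acting on $e_2,\dots,e_n$. We obtain every
hyperplane that contains $e_1$. The hyperplane with equation $\chi$ corresponds
to the line spanned by $e_1\otimes\chi$.
\end{proof}

We call $y_p$ {\sl special at} $\p$ if $\p\mid v_p$ and $y_p$ lies in the image
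of this injection.

\section{Heights and algebraicity}\label{HT}

Let $y\in\Sigma_I$. At each place $\p$ we define a norm $\|\cdot\|_{y,\p}$ on
the tangent space of $\fL$. If $\p$ lies above $p\in I$ and $y_p$ is special at
$\p$, its unit ball is the lattice of Lemma \ref{local}(ii). At all other places
it is the standard norm on $K^d$, Euclidean at infinity and the maximum norm
otherwise. The description by $dj_y$ shows that these norms are defined over a
number field and are Galois-equivariant in the pair $(y,\p)$.

Let $h_y$ be the resulting absolute logarithmic height of vectors. Using the
dual norms and Pl\"ucker coordinates, we also define it for linear forms and for
spaces of linear forms, all over $\Qb$. Enlarging a lattice increases the dual
norm. So the height of a space of linear forms is nonnegative, and it does not
decrease when $I$ is enlarged.

\begin{lem}\label{gain}
For every $C$ there is a finite set $I\subset P$ such that $h_y(\chi)\ge C$ for
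all $y\in\Sigma_I$ and all nonzero linear forms $\chi$.
\end{lem}

\begin{proof}
By \eqref{div}, there are disjoint finite sets $I_1,\dots,I_d\subset P$ with
$$\sum_{p\in I_i}\frac{\log p}{2p\,[K:\Q]}\ge dC\qquad(1\le i\le d).$$
Let $I$ be their union, and fix $y$ and $\chi$. For $0\le i\le d$, consider the
part of $y$ indexed by $I_1\cup\dots\cup I_i$. Let $K_i$ be its field of
definition and $h_i$ the height attached to it. Let $Z_i$ be the span of the
conjugates of $\chi$ over $K_i$. Then $Z_0\supset\dots\supset Z_d\ne0$ and
$\dim Z_0\le d$. So $Z_{i-1}=Z_i$ for some $i$. Call this space $Z$. It has a
basis of conjugates of $\chi$ over $K_i$, and Hadamard's inequality gives
$$h_i(Z)\le d\,h_i(\chi)\le d\,h_y(\chi).$$

We now bound $h_i(Z)-h_{i-1}(Z)$ from below. Let $p\in I_i$ and fix
$\p\mid v_p$. The places above $v_p$ contribute $1/[K:\Q]$ times the average,
over $\sigma\in\Gal(\Qb/K)$, of the contribution of $(\sigma Z,\sigma y_p)$ at
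$\p$. The space $Z$ is defined over $K_{i-1}$, which is linearly disjoint from
$K(X[p])$. So, when the restriction of $\sigma$ to $K_{i-1}$ is fixed,
$\sigma Z$ is fixed and $\sigma y_p$ is uniformly distributed in $\Sigma_p$.

The vectors of $\uu_\p/p\uu_\p$ killed by the reduction of $\sigma Z$ form a
proper subspace. At least $p^{d-1}$ lines lie outside it. If $\sigma y_p$
corresponds to such a line, the Pl\"ucker norm of $\sigma Z$ is multiplied by
$p$. Since $\#\Sigma_p\le2p^d$, the average is at least $(\log p)/2p$. Summing
over $p\in I_i$ gives $h_i(Z)\ge dC$.
\end{proof}

\begin{prop}\label{alg}
The Zariski closure of $\fL$ in $\cS_K$ has dimension $d$.
\end{prop}

\begin{proof}
Let $C$ be large and take $I$ as in Lemma \ref{gain}. We write $c_0$ for
constants independent of $I$ and $c_1$ for constants that may depend on $I$.
Neither depends on the parameters $D$ and $\kappa$ below.

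Let $y\in\Sigma_I$. By the absolute Siegel lemma \cite{RT}, there is a basis
$\xi_1,\dots,\xi_d$ of $\Qb^d$ with
$\sum h_y(\xi_i)\le h_y(\xi_1\wedge\dots\wedge\xi_d)+c_0$. By Hadamard's
inequality, the dual basis satisfies $h_y(\xi_i^\vee)\le c_0-h_y(\xi_i)$. Hence
\begin{equation}\label{small}
h_y(\xi_i)\le c_0-C\qquad(1\le i\le d).
\end{equation}

Suppose that the closure of $\fL$ has dimension greater than $d$. Hecke
correspondences are finite, so the same is true of the image of $j_{y_0}$, for a
fixed $y_0\in\Sigma_I$. Thus there are at least $D^{d+1}/(d+1)!$ monomials of
degree $D$ that are linearly independent on this image.

Fix a large integer $\kappa$. Ask that a combination $f$ of these monomials be
such that every $f\circ j_y$ vanishes to order $\kappa D$. This gives at most
$c_1(\kappa D)^d$ linear equations over a number field that depends only on $I$.
In affine coordinates, the series $j_y$ are integral at almost all places by
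Lemma \ref{integral}, and they have positive radius of convergence at all
places. So the equations have height at most $c_1\kappa D$. For large $D$,
Siegel's lemma gives a nonzero solution $f$ with integer coefficients of
absolute value at most $e^D$.

Let $m\ge\kappa D$ be the least order of vanishing of the series $f\circ j_y$.
It is finite because $f\circ j_{y_0}\ne0$. Choose $y$ where it is attained.
Divide $f$ by the $D$th power of a coordinate that does not vanish at $X_y$, and
let $Q\ne0$ be the part of degree $m$ of $f\circ j_y$. Put $\rho_\p=\rho_w$ if
$\p$ lies above a place $w$ as in Lemma \ref{disc}, and $\rho_\p=1$ otherwise.
We claim that
\begin{equation}\label{cauchy}
|Q(\xi)|_\p\le C_\p^D\,\rho_\p^{-m}\,\|\xi\|_{y,\p}^m
\end{equation}
for all $\xi$ and $\p$, where the $C_\p$ depend only on $I$ and almost all of
them equal $1$.

Above the primes of $I$, this is Lemma \ref{local}. At the archimedean places
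and above $S$, Lemma \ref{disc} shows that $j_y$ is analytic on the closed
polydisc of radius $\rho_\p$. It is given there by bounded homogeneous
coordinates, and \eqref{cauchy} is Cauchy's inequality. At the remaining places
the kernel of $X\to X_y$ is \'etale, so $j_y$ is integral by Lemma
\ref{integral}. This proves the claim. Note that the radii $\rho_\p$ do not
depend on $I$.

Write $Q$ in the basis $\xi_1,\dots,\xi_d$ and apply the product formula to a
nonzero coefficient. By \eqref{small} and \eqref{cauchy},
$$m(C-c_0)\le c_1D.$$
Choose first $C\ge c_0+1$, then $I$, and then $\kappa>c_1$. This contradicts
$m\ge\kappa D$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainQ} and \ref{mainE}]
Embed $K$ in $\C$ and let $Y\subset\cS_\C$ be the Zariski closure of $\fL$. By
Proposition \ref{alg}, $\fL$ is a branch of the irreducible variety $Y$ at $x$.
Consider the period map on the universal cover of a resolution of $Y$. By
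analytic continuation, the Zariski closure of its image is $\A^0(\C)\cdot F$. In
particular, this orbit is stable under monodromy.

The orbit lies in $\M(\C)\cdot F$, and $x\in Y$. So the generic Mumford--Tate
group on $Y$ is that of $X$. By Andr\'e's theorem \cite{And}, the connected
algebraic monodromy group is a normal subgroup of $\M^{\der}$. It is nontrivial,
because $d>0$ and the period map is not constant. By Lemma \ref{dims},
$\M^{\der}$ is almost simple, so it is the connected monodromy group. Hence
$\A^0(\C)\cdot F=\M(\C)\cdot F$, which contradicts Lemma \ref{dims}. Therefore
$\A^0=\M$. As we saw in Section \ref{MG}, this implies Ogus's conjecture for
$X$.
\end{proof}

\begin{rem}\label{limit}
When $r$ is a perfect power, $G_\ell$ may act through a spin representation or a
general tensor product. For a spin representation, the subspaces $W$ analogous
to those in Lemma \ref{match} give equality in Theorem \ref{slope}, so that
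lemma no longer follows. The Mumford--Tate conjecture is out of reach of this
method for another reason. The subgroups $\G_v$ are not known to come from a
single subgroup over $K$, so they do not provide one formal subscheme $\fL$ over
a number field.
\end{rem}

\end{document}
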